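# Incremental Cycle Detection and Strong Components in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to detect the first cycle, and how to maintain the strong components, in a directed graph to which arcs are added one at a time. We give a Las Vegas algorithm that handles $m$ insertions into an $n$-vertex graph in $O(m\log^c n)$ expected time, where $c$ is an absolute constant. For sparse graphs, the best previous bounds were $m\exp(\log^{\gamma}m)$ for constants $\gamma$ close to 1, obtained with interior point methods, and $\tilde O(m^{4/3})$, obtained without them. Our algorithm alternately splits and merges sets of vertices that together contain every cycle. We measure its progress against a topological order of the final graph, which it never sees.

## 1 Introduction

A single depth-first search finds the strong components of a directed graph, and a cycle if there is one, in linear time [20]. A long-standing question is how much harder these tasks become when the arcs arrive on-line and the answer is needed after each arrival. We show that they become harder by at most a polylogarithmic factor.

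Our terminology is as follows. The graph has $n$ vertices, starts with no arcs, and receives $m$ arcs, where $m=\Omega(n)$. There are no loops or multiple arcs. Vertex $u$ *reaches* $v$, written $u\leadsto v$, if there is a path, possibly empty, from $u$ to $v$. We then call $u$ an *ancestor* of $v$ and $v$ a *descendant* of $u$. A *strong component* is a maximal set of vertices that reach one another. The notation $\tilde O$ hides polylogarithmic factors.

Haeupler et al. [12] solved both problems in $O(m^{3/2})$ total time. Bender, Fineman, Gilbert, and Tarjan [1], whose paper is our starting point, obtained $O(\min\{m^{1/2},n^{2/3}\}m)$ and $O(n^2\log n)$. The second bound is near-linear for dense graphs, and later work has concentrated on sparse ones. Using random sampling, Bernstein and Chechik [3] detected cycles in $\tilde O(m\sqrt n)$ time. Bhattacharya and Kulkarni [6] achieved $\tilde O(m^{4/3})$, and Bernstein, Dudeja, and Pettie [4] extended that bound to strong components.

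Chen et al. [7] then solved both problems deterministically in $m\exp(O(\log^{167/168}m\log\log m))$ time, by combining an interior point method with a data structure for minimum-ratio cycles. Kyng et al. [16] recently lowered the exponent $167/168$ to $20/21$ for thresholded minimum-cost flow, which includes cycle detection. Under arc *deletions*, a near-linear bound for strong components is known [5]. We prove its counterpart for insertions.

**Theorem 1.** *There is a randomized algorithm that maintains the strong components of a directed graph under $m$ arc insertions, and in particular detects the first cycle, in $O(m\log^c n)$ expected total time, for an absolute constant $c$. Its answers are always correct.*

Our approach begins with a familiar recursion. Give the vertices random priorities, and label each vertex with its best ancestor and its best descendant. The vertices of a cycle get equal labels, so we can recurse on the sets of equally labeled vertices. Such labels go back to Cohen [8] and were applied to cycle detection in [9]; related recursions and partitions appear in [3, 10]. The recursion has logarithmic depth. But every change of label is a new insertion for the next depth, so the work can multiply at each depth.

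We stop this growth by merging. If some depth receives far more insertions than there are vertices, its subproblems overlap heavily, and we replace them by fewer and larger ones. This rules out size as a measure of progress. Instead we ask how *narrow* a subproblem is in a topological order of the final graph. The repetition that makes a depth expensive also lets it learn to produce narrow subproblems, by a rule like that of the perceptron [17]. Learning can gain any polylogarithmic factor, whereas merging loses only a fixed one.

We borrow several other tools: periodic rebuilding [2], averaging along matchings and its entropy analysis from the cut-matching game [14, 15], Cauchy sketches [13, 18], boosting [11], and least-element lists [8]. We use no interior point method and no dynamic sparsifier.

The rest of the paper has eight sections. Section 2 fixes conventions. Sections 3 and 4 develop subroutines. Section 5 gives the splitting algorithm and Section 6 the merging algorithm. Section 7 combines them to prove Theorem 1. Section 8 lists some extensions, and Section 9 some open problems.

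## 2 Covers and Conventions

We first make the degrees bounded. Replace each vertex by a directed path that passes through it and grows at both ends. To insert $(v,w)$, append a vertex to the path of $v$, prepend a vertex to the path of $w$, and add an arc from the first new vertex to the second. This preserves reachability among the original vertices and keeps all degrees at most three.

From now on $n$ is the number of vertices of the new graph, all regarded as present from the start. Our goal is $\tilde O(n)$ time. Let $L=\lceil\lg n\rceil$, assume that $n$ exceeds a suitable constant, and set
$$\varepsilon=L^{-72},\qquad D=L^5/\varepsilon^2,\qquad Y=D/\varepsilon,\qquad f=1/(L^{12}YD),\qquad \rho=\varepsilon f/Y .$$

Fix the insertion sequence. For the analysis only, fix a numbering $\pi$ of the vertices by integers in $[1,n]$ with two properties in the final graph. Every arc $(u,v)$ has $\pi(u)\le\pi(v)$, and two vertices have equal numbers exactly when they are in the same strong component. The analysis applies equally to each prefix of the sequence, with its own $\pi$.

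A *cover* is a growing family of growing vertex sets, called *clusters*. Define
$$\operatorname{width}(K)=\max_{x\in K}\pi(x)-\min_{x\in K}\pi(x),$$
$$\operatorname{size}(\mathcal K)=\sum_{K\in\mathcal K}|K|,\qquad \operatorname{spread}(\mathcal K)=\sum_{K\in\mathcal K}\min_{a\in\mathbb Z}\sum_{x\in K}|\pi(x)-a|,$$
all evaluated at the end of the sequence. If the spread is zero, every cluster lies within a strong component. We shall maintain $O(L)$ covers of expected size $\tilde O(n)$, each having about half the expected spread of the one before.

Our subroutines build auxiliary graphs whose nodes stand for vertices and whose arcs stand for arcs. Thus $\pi$ is defined on nodes, and $u\leadsto v$ implies $\pi(u)\le\pi(v)$.

Each subroutine has its own random bits, and *its input never depends on those bits*. We therefore analyze it conditioned on its entire input. All inputs have polynomial size; Section 7.3 enforces this. A quantity is *negligible* if it can be made $O(n^{-b})$, for any desired constant $b$, by adjusting constants. In a few unlikely situations the algorithm *gives up*: from then on it recomputes the components after every insertion, in $O(n^2)$ total time. Real numbers are kept to polylogarithmically many bits, which affects our estimates negligibly.

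## 3 Two Searches with Bounded Capacity

In both searches the input is a growing graph of bounded degree, some of whose nodes are declared to be *terminals* when they arrive. A terminal is *active* until it *retires*, which is permanent. The integer $Q$ is a parameter.

### 3.1 A Search for Brackets

The first search places most nodes between two terminals without overusing any terminal. Its input also switches nodes on and off. Let $N$ bound both the number of nodes and the total number of times that nodes are switched on.

Each terminal draws a *rank* in $\{0,\dots,R\}$, where $R=O(L)$ and $2^R\ge N$. The rank is at least $r$ with probability $2^{-r}$. A terminal of rank $r$ has *capacity* $Q2^r$. Greater rank is *better*, with ties broken by order of arrival.

After each update the active terminals, from best to worst, *take* the nodes that they reach and that no better active terminal reaches. If this would raise the number of distinct nodes ever taken by a terminal above its capacity, the terminal retires instead. The *left name* of a node is the terminal that currently has it, if any. *Right names* are defined in the same way in the reversed graph, with independent ranks.

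Whenever a node is switched on, or changes a name while it is on, we count one *use* of each of its names. A name is *closed* once its uses exceed $Q^2$ times its capacity. If a node has left name $z$ and right name $z'$, and neither is closed, its *bracket* is $(z,z')$. Otherwise it has no bracket. An *entry* into a bracket occurs when a node with that bracket is switched on, or when a node that is on acquires the bracket.

**Lemma 2.** *A node $x$ with bracket $(z,z')$ satisfies $z\leadsto x\leadsto z'$. The nodes of a cycle all have the same bracket, or all have none. In expectation:*

*(a) there are $O(QLN)$ entries in all;*

*(b) for each terminal $z$, there are $O(Q^3L)$ entries into brackets containing $z$;*

*(c) $O(LN/Q)$ terminals ever lack a bracket;*

*(d) the running time is $\tilde O(QN)$.*

*Proof.* The left name of a node is its best active ancestor, and its right name is its best active descendant. This gives the first two statements.

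A capacity has expectation $O(QL)$, which gives (b). When a node changes to a better name, it has never had that name before. It changes to a worse name, or to none, only when its current name retires. So the number of name changes is at most twice the total capacity. The expected number of uses is therefore $O(QLN)$, which gives (a).

A terminal lacks a bracket only if it has retired from one of the two searches or one of its names is closed. The closed names have total capacity at most $Q^{-2}$ times the number of uses. Hence they take $O(LN/Q)$ nodes in expectation.

We next count retirements, say from the left search. Call a node *$r$-open* when it has no left name of rank greater than $r$. Let $Z_r$ be the set of terminals $w$ of rank at most $r$ for which more than $Q2^r$ nodes are, at some time, both $r$-open and reached by $w$. A terminal of rank $r$ that retires is in $Z_r$, and $Z_R$ is empty. So the number of retirements is at most $\sum_{r<R}|Z_r\setminus Z_{r+1}|$.

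Fix $r$, and condition on the terminals of rank greater than $r+1$ and on their ranks. This determines $Z_{r+1}$. Each other terminal has rank $r+1$ independently, with probability at least $2^{-r-2}$. For a node $x$, list those other terminals that are outside $Z_{r+1}$, in the order in which they come to reach $x$. The first one of rank $r+1$ never retires, so once it reaches $x$, node $x$ is never again $r$-open.

In expectation, then, at most $2^{r+2}$ listed terminals reach $x$ while it is $r$-open. Summing over $x$ gives $\mathbb E|Z_r\setminus Z_{r+1}|\le 4N/Q$. This proves (c).

For (d), propagate names along arcs, best name first, using a heap. The search from $z$ can stop at nodes with better names, since those nodes form a set closed under successors. When a terminal retires, erase its name and rename its nodes from their predecessors and from the active terminals among them. Every step of a search either changes a name or belongs to the last, abandoned search of a retiring terminal. The cost of that search is bounded by the terminal's capacity. ∎

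### 3.2 A Search for a Closed Set

The second search maintains a set $U$ that is closed under successors and contains the active terminals. Here we need the number of changes to be small compared with the number of *non-terminals* affected, so we reveal ranks gradually.

Every terminal starts with rank 0. It can *claim* nodes that are not active terminals. The rank of such a node is the greatest rank of an active terminal that has claimed it, or $-1$ if there is none. An active terminal counts as its own claimant. The set $U$ consists of the nodes of nonnegative rank. After each update, repeat the following step as long as possible.

**Claim Step:** Find an arc $(u,v)$ such that $v$ is not an active terminal and has smaller rank than $u$. Let $z$ be an active claimant of $u$ of greatest rank, say $r$. Let $z$ claim $v$. If $z$ has now made $Q2^r$ claims while at rank $r$, toss a fair coin: either promote $z$ to rank $r+1$, or retire it.

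**Lemma 3.** *Suppose $Q\ge L^2$, and let $N_0$ be the number of non-terminals ever claimed. A terminal claims only nodes that it reaches, and it makes $O(QL)$ claims in expectation. The expected number of retirements is $O(L/Q)\,\mathbb E N_0$. Apart from arrivals of terminals, the expected number of times that nodes enter or leave $U$ is $O(L^2)\,\mathbb E N_0$. The time is $\tilde O(1)$ per node and per claim.*

*Proof.* No terminal claims a node twice, so ranks are $O(L)$. A terminal attains rank $r$ with probability at most $2^{-r}$, which bounds its expected number of claims. The cost of a promotion or retirement is proportional to the number of claims made at the last rank, which gives the time bound.

Let $N_1$ be the number of nodes ever claimed. Let $T_r$ be the number of coins tossed at rank $r$. Let $S_{r+1}$ be the number of terminals that attain rank $r+1$ and toss no further coin.

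After a terminal that never retires claims a node at rank $r$, no other terminal can claim that node at rank $r$. Hence $Q2^rS_{r+1}\le N_1$. The coins are fair, so $\mathbb ET_r=2\,\mathbb E(T_{r+1}+S_{r+1})$. Therefore
$$2^r\,\mathbb ET_r\le 2^{r+1}\,\mathbb ET_{r+1}+2\,\mathbb EN_1/Q,$$
and so $2^r\,\mathbb ET_r=O(L/Q)\,\mathbb EN_1$ for every $r$.

There are at most $T_0$ retirements, and $N_1\le N_0+T_0$. It follows that $\mathbb EN_1\le2\,\mathbb EN_0$, which gives the bound on retirements.

The terminals that retire make at most $\sum_rQ2^rT_r$ claims, and this sum has expectation $O(L^2)\,\mathbb EN_0$. A node leaves $U$ only when it or one of its claimants retires. The number of entries exceeds the number of departures by at most $N_1$. ∎

## 4 Averaging along Matchings

Suppose that some nodes of a static graph have real values $\varphi$. Call a pair $(u,v)$ of them *inverted* if $u\leadsto v$ and $\lfloor\varphi(u)\rfloor\ge\lfloor\varphi(v)\rfloor+2$.

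If the graph has $N$ nodes and bounded degree, and the values have polylogarithmic range, we can find a maximal matching of inverted pairs deterministically in $\tilde O(N)$ time. Contract the strong components. For each integer $\theta$ in turn, give unit supply to the unmatched nodes with $\lfloor\varphi\rfloor\ge\theta$, unit demand to the unmatched nodes with $\lfloor\varphi\rfloor\le\theta-2$, and infinite capacity to the arcs. Sleator and Tarjan's algorithm [19] finds a blocking flow in this acyclic network, one path at a time, in $O(N\log N)$ time. Match the two ends of each path.

We also need some facts about probability distributions on nodes. Here $\|\cdot\|$ is the $\ell_1$ norm. Suppose that each node $x$ holds a distribution $p_x$, initially concentrated on $x$. Let
$$\operatorname{dev}(x)=\mathbb E_{w\sim p_x}|\pi(w)-\pi(x)|.$$
To *average* $u$ and $v$ is to replace both $p_u$ and $p_v$ by their mean.

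* **(A1)** Averaging raises the total entropy by at least $\|p_u-p_v\|^2/4$. This follows from Pinsker's inequality.
* **(A2)** Averaging raises $\sum_x\operatorname{dev}(x)$ by at most $|\pi(u)-\pi(v)|$.
* **(A3)** If $\|p-q\|\le1$, then $|a-b|\le2(\mathbb E_p|\pi-a|+\mathbb E_q|\pi-b|)$ for all numbers $a$ and $b$. This holds because $p$ and $q$ share at least half their mass.

We never store the distributions. Let $\xi$ be a vector of independent standard Cauchy variables, and let $s$ be a uniformly random angle. Then $\langle p-q,\xi\rangle$ is Cauchy with scale $\|p-q\|$, so
$$\mathbb E\big(\cos(\langle p,\xi\rangle+s)-\cos(\langle q,\xi\rangle+s)\big)^2=1-e^{-\|p-q\|}.$$
The *sketch* of $p$ consists of the numbers $\langle p,\xi\rangle$ for $L^4$ independent choices of $(\xi,s)$. It is linear in $p$. Let $\sigma(p)$ be the vector of the corresponding cosines, divided by $L^2$. Take any polynomial number of distributions that do not depend on these choices. By Hoeffding's inequality, except with negligible probability, every two of them satisfy
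$$\|\sigma(p)-\sigma(q)\|_2^2=1-e^{-\|p-q\|}\pm O(L^{-3/2}).\tag{1}$$
In particular, the sketches determine $\|p-q\|$ to within $O(L^{-3/2})$.

The next lemma finds a few pairs whose lengths control the lengths of nearly all pairs. For a multiset $\Gamma$ of pairs $(u,v)$ with $u\leadsto v$, let $\operatorname{len}(\Gamma)=\sum(\pi(v)-\pi(u))$.

**Lemma 4.** *Given a static graph of bounded degree with $N$ nodes and $k$ terminals, we can compute in $\tilde O(N)$ time a union $\Gamma$ of $D$ matchings of pairs $u\leadsto v$ of terminals, with the following property. There exist a set $C$ of terminals with $\mathbb E|C|=O(\varepsilon k)$, and numbers $d(x)\ge0$ with $\sum_xd(x)\le\operatorname{len}(\Gamma)$, such that*
$$\pi(v)-\pi(u)\le2(d(u)+d(v))$$
*for all terminals $u\leadsto v$ outside $C$.*

*Proof.* Give the terminals distributions as above, and repeat the following $D$ times. Compute fresh sketches by replaying the earlier averagings. Let $\varphi(x)$ be the inner product of $\sigma(p_x)$ with a fresh standard Gaussian vector, truncated to $[-L,L]$. Find a maximal matching of inverted pairs, add it to $\Gamma$, and average each matched pair.

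Call a pair $u\leadsto v$ *far* if $\|p_u-p_v\|>1$. Call an iteration *rich* if, at its start, there is a matching of at least $\varepsilon k$ far pairs. By (1), a far pair is inverted with probability $\Omega(1)$. So a rich iteration matches $\Omega(\varepsilon k)$ pairs in expectation.

Also by (1), except with negligible probability, no pair at distance less than $L^{-3/2}$ is inverted. By (A1), a rich iteration therefore raises the expected entropy by $\Omega(\varepsilon k/L^3)$. The entropy never falls and is always $O(kL)$. So the expected number of rich iterations is $O(L^4/\varepsilon)$, and all $D$ are rich with probability $O(\varepsilon)$.

If all are rich, let $C$ contain every terminal and let $d=0$. Otherwise consider the start of an iteration that is not rich. Let $C$ consist of the ends of a maximal matching of far pairs, and let $d=\operatorname{dev}$. Then (A2) and (A3) give the lemma. ∎

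## 5 An Algorithm for Splitting a Cluster

A *stream* on a cluster $K$ is a sequence of two kinds of operations, interleaved with the arc insertions. A *put* makes a vertex of $K$ *present* and places it in a specified *cell*, taking it out of its former cell. A *clear* makes all vertices absent. Let $X$ be the number of puts.

We divide the stream into *rounds*. A round begins just after a put, and the $k$ vertices then present are its *veterans*. It absorbs the next $\lfloor k/4\rfloor$ puts. The put after those ends it and begins the next round. A clear also ends the round, and the next put begins a new one. Summed over all rounds, $\sum k\le5X$.

Each vertex of $K$ has a *height* $y(x)\in[-Y,Y]$, initially zero. Heights change only between rounds, and they survive clears. Let $Q=L^6$. The *splitter* carries out Steps 1 and 2 throughout each round, with fresh random bits, and Step 3 at the end of the round.

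**Step 1 (maintain levels):** For each integer $\theta\in[-Y,Y]$, run the search of Section 3.2 on the subgraph induced by the present vertices. Its terminals are the vertices of height at least $\theta$. Let $U_\theta$ be the set it maintains. The *level* of $x$ is $-Y-1+|\{\theta:x\in U_\theta\}|$. The level is *proper* if it equals $\lfloor y(x)\rfloor$ or $\lfloor y(x)\rfloor+1$.

**Step 2 (maintain classes):** Maintain a graph $H$ with one node for each triple (vertex, cell, level) that has occurred in the round. Two nodes are joined by an arc if their vertices are, and they have the same cell and level. A node is on while its triple is current. The terminals are the triples formed by a veteran, its cell at the start of the round, and a proper level.

Run the search of Section 3.1 on $H$. The present vertices whose current nodes share a bracket form a *class*. A veteran *fails* if its level becomes improper or if one of its terminals lacks a bracket. All classes are emptied when the round ends.

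**Step 3 (update heights):** Find a maximal matching $M$ of pairs of present vertices that are inverted with respect to $y$, in the graph of Step 1. For each $(u,v)\in M$, lower $y(u)$ by $1/2$ and raise $y(v)$ by $1/2$. Apply Lemma 4 to $H$ to obtain $\Gamma$. For each $(u,v)\in\Gamma$, lower $y(u)$ by $f$ and raise $y(v)$ by $f$. Finally, truncate all heights to $[-Y,Y]$.

The *width* of a class is the width of the set of all vertices that are ever in it. Let $W$ be the sum, over all entries into classes, of the width of the class entered.

**Lemma 5.** *If a cycle lies in one cell and contains a veteran that has neither failed nor been put again in the current round, then the cycle lies in one class. In expectation, the splitter causes $O(X/L^3)$ failures and $O(L^9X)$ entries, and it takes $\tilde O(X)$ time. Moreover,*
$$\mathbb EW=O(L^{19})\,(|K|Y/f+\varepsilon X)\operatorname{width}(K).$$

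*Proof.* Each $U_\theta$ is closed under successors, so the vertices of the cycle have the same level. Their current nodes thus form a cycle of $H$. The veteran's node is a terminal with a bracket, so all these nodes have that bracket.

For the rest of the proof, regard the last round as ending with the input. We first study the *energy* $\sum_xy(x)^2$.

* A pair of $M$ has $y(u)-y(v)>1$, so it lowers the energy by at least $1/2$.
* The two ends of a pair of $\Gamma$ have the same level, and it is proper for both. So after the changes due to $M$, their heights differ by at most 3. There are at most $Dk$ such pairs, and each vertex is in at most $2D$ of them. Together they raise the energy by at most $6fDk+4f^2D^2k=O(fDk)$.
* Truncating a height by an amount $t$ lowers the energy by at least $2Yt$.

The energy starts at zero and is never negative. Hence, over all rounds,
$$\sum|M|=O(fDX),\qquad\text{total truncation}=O(fDX/Y).\tag{2}$$

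Now fix a round, and let $k^*=k+YQ^2|M|$. By (2) and the choice of $f$, we have $\sum k^*=O(X)$.

A non-terminal claimed in the search for $\theta$ either has $\lfloor y\rfloor=\theta-1$ or forms an inverted pair with its claimant. In the second case it or its claimant is matched by $M$. The matching $M$ does not depend on the coins of Step 1. So by Lemma 3 the second case arises for $O(YQL|M|)$ pairs of a node and a threshold, in expectation. The first case arises for $O(k)$ such pairs.

A vertex gets an improper level only if it retires from some search or is claimed as in the second case. By Lemma 3, in expectation $O(Lk^*/Q)$ vertices do so, and there are $O(L^2k^*)$ changes of level.

Lemma 2 therefore applies to $H$ with $\mathbb EN=O(L^2k^*)$. It gives $O(L^3k^*/Q)$ further failures and $O(QL^3k^*)$ entries. Summing over rounds proves the bounds on failures, entries, and time.

It remains to bound $W$. The class with bracket $(z,z')$ has width at most $\pi(z')-\pi(z)$. This is at most $2(d(z)+d(z'))$ if neither terminal is in $C$, and at most $\operatorname{width}(K)$ in any case. Neither $C$ nor $d$ depends on the ranks drawn in Step 2. By Lemma 2(b), the expected contribution of the round to $W$ is
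$$O(Q^3L)\,\big(\mathbb E\operatorname{len}(\Gamma)+\varepsilon k\operatorname{width}(K)\big).$$

Let $\bar y(x)$ be the sum of all changes made to $y(x)$ other than truncations. Every such change transfers height from a vertex to one of its descendants. Hence $\sum_x\bar y(x)=0$, and
$$f\sum\operatorname{len}(\Gamma)\le\sum_x\pi(x)\bar y(x)\le\operatorname{width}(K)\sum_x|\bar y(x)|.$$
By (2), $\sum_x|\bar y(x)|\le Y|K|+O(fDX/Y)$. Since $D/Y=\varepsilon$, the bound on $\mathbb EW$ follows. ∎

## 6 An Algorithm for Merging Classes

The *merger* receives a changing collection of classes and builds a small cover that contains most of them. The members of the classes are *copies* of vertices. A copy is in at most one class at a time, and no class contains two copies of the same vertex.

The copies are divided into $g$ *groups*, each consisting of at most $1/\varepsilon$ copies of one vertex. Let $T$ be the number of entries into classes, and define $W$ as in Section 5.

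Let $h$ be a sufficiently large constant multiple of $L$, and set
$$\eta=1/(60h),\qquad J=L/\eta,\qquad\alpha=L^{-18},\qquad\lambda=\rho L^{15}.$$
There are $J$ *layers*, with independent sketches. In each layer, every group holds a distribution on groups, initially concentrated on itself. By the distribution of a copy we mean that of its group.

We divide the life of a class into *epochs*. An epoch $e$ begins with the $b_e\ge1$ current members of the class, its *founders*. It absorbs the next $\lfloor\eta b_e\rfloor$ entries and exits. The entry or exit after those ends it, and begins the next epoch if the class is nonempty. The *members* of $e$ are its founders and the entrants it absorbs. There are at most $2b_e$ of them. Let $\operatorname{width}(e)$ be the width of the class. Then
$$\sum_eb_e=O(LT),\qquad\sum_eb_e\operatorname{width}(e)=O(LW).\tag{3}$$

An epoch may be *rejected*, in which case we *report* all its members, past and future. We do Step 1 when an epoch begins. We then do Steps 2 and 3 for each founder, and later for each entrant as it arrives. Step 4 is maintained throughout.

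**Step 1 (begin the epoch):** In each layer $j$, let the *reference* $r_e^j$ be the mean of the founders' distributions. Then, in each layer, replace the distribution $p$ of each founder by $(1-\alpha\rho)p$ plus mass $\alpha\rho$ on its own group. Set the *quota* of $e$ to $\lfloor\lambda b_e+u\rfloor$, where $u$ is uniform in $[0,1)$. Set the *load* of $e$ in each layer to zero.

**Step 2 (train on member $x$):** Let $w=1$. For $j=1,\dots,J$:

1. Add $w$ to the load of $e$ in layer $j$. If this load exceeds $2b_e$, reject $e$ and end the step.
2. If $w\ge1/\rho$, call $x$ *heavy* and end the step.
3. From the sketches, compute an estimate $\delta\in[0,2]$ of the distance between the distribution of $x$ in layer $j$ and $r_e^j$.
4. With probability $\rho w$, average $x$ and a uniformly random founder in layer $j$.
5. Multiply $w$ by $(1+\delta)/(1+5\eta)$.

We do this step even if $e$ has already been rejected.

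**Step 3 (admit member $x$):** Skip this step if $e$ has been rejected. The *distance* between two epochs is the mean, over the layers, of the distance between their references. A group may have an *anchor*, which is an epoch.

If the group of $x$ has an anchor whose estimated distance from $e$ is at most $28\eta$, join that anchor to $e$ by an undirected edge. Otherwise $e$ must *adopt* $x$. This uses one unit of its quota and makes $e$ the anchor of the group. If no quota remains, reject $e$ instead.

**Step 4 (maintain the cover):** Give each epoch a random priority. For $0\le i\le h$, let $c_i(e)$ be the best epoch within $i$ edges of $e$. The cover has one cluster for each epoch $c$. It contains the vertices adopted by every epoch $e$ that has ever had $c_i(e)=c$ for some $i$. Give up if some epoch $e$ has no $i$ with $c_{i-1}(e)=c_{i+1}(e)$.

**Lemma 6.** *The merger gives up with negligible probability. Until it does, each class is contained in a cluster, or else all its current members have been reported since they last entered it.*

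*Proof.* The graph of epochs does not depend on the priorities. The distinct values among the $c_i(e)$ are records in a random sequence of polynomial length. Except with negligible probability there are $O(L)$ of them, for every epoch at every time. If $h$ is large enough, three consecutive values are then equal.

Suppose that the current epoch $e$ of a class has not been rejected, and that $c_{i-1}(e)=c_{i+1}(e)=c$. The vertex of each member has been adopted by an epoch $a$ that is equal or adjacent to $e$. The ball of radius $i$ around $a$ lies between the balls of radii $i-1$ and $i+1$ around $e$. So $c_i(a)=c$, and the cluster of $c$ contains the class. ∎

The distributions in layer $j$ depend only on the sketches of *earlier* layers. So by (1), except with negligible probability, all estimates are correct to within $\eta$. We assume this from now on.

**Lemma 7.** *In expectation, the merger makes $O(T/L^{12}+L^5g/\rho)$ reports, builds a cover of size $O(L^2g+\rho L^5T)$, and takes $\tilde O(g+T)$ time.*

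*Proof.* In each layer, an epoch causes at most $2\rho b_e$ averagings in expectation. Let the *movement* of a layer be the total distance traveled by its distributions. By (3), its expectation is $O(\rho LT)$.

We first count adoptions. An epoch has at most $2\rho b_eJ$ heavy members. Suppose that a member passes through all the layers. Its final weight is less than $3/\rho$, so its estimates satisfy
$$\sum_j\ln(1+\delta_j)\le5\eta J+\ln(3/\rho)\le6\eta J.$$
We have $\ln(1+\delta)\ge\delta/2$ on $[0,2]$. So just before Step 2, the mean distance of its distributions from the references was at most $13\eta$.

Consider two consecutive adoptions from one group, neither of a heavy member. The two adopting epochs are at distance greater than $27\eta$. So the distributions of the group moved by more than $\eta$ in between, on average over the layers. Hence the expected number of adoptions is
$$A=O(g+\rho JLT+\rho LT/\eta)=O(g+\rho L^3T).$$
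Each $c_i(e)$ changes $O(L)$ times in expectation, so an adoption adds a vertex to $O(L^2)$ clusters. This gives the size bound. It also gives the time bound, since a change of $c_i(e)$ is propagated once along each edge at $e$.

To count reports, we bound the sum of $b_e$ over three kinds of epochs.

*Epochs that exhaust their quota.* If $\lambda b_e\ge1$, such an epoch has made at least $\lambda b_e/2$ adoptions. If $\lambda b_e<1$, the first adoption that an epoch attempts succeeds with probability $\lambda b_e$, since its quota has had no effect until then. So the expected sum is at most $2A/\lambda=O(g/\rho+T/L^{12})$.

*Disturbed epochs.* Follow each founder from the start of $e$ until it exits or $e$ ends. Call $e$ *disturbed* if, in some layer, the distributions of its founders move a total of more than $\eta b_e$ during these periods. A movement of a group is counted by at most $1/\varepsilon$ epochs. So the expected sum is $O(J\rho LT/(\varepsilon\eta))=O(T/L^{12})$.

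*Undisturbed epochs in which a load exceeds $2b_e$.* Consider the first time this happens in $e$. It cannot happen in layer 1, so suppose it happens in layer $j+1$. The members that have passed through layer $j$ satisfy
$$\sum w\le2b_e,\qquad\sum w(1+\delta)>2b_e(1+5\eta),$$
where $w$ and $\delta$ are their values in layer $j$. Hence $\sum w\delta>10\eta b_e$.

For each such member, let $\delta'$ be the mean distance in layer $j$ between its distribution and those of the founders, at the time it is processed. At most $\eta b_e$ founders have exited, and $e$ is undisturbed. So the founders' distributions have moved by at most $3\eta$ on average since the reference was formed, and $\delta\le\delta'+4\eta$. Thus $\sum w\delta'>2\eta b_e$. By the Cauchy–Schwarz inequality,
$$\sum w\delta'^2\ge2\eta^2b_e.$$

By (A1), line 4 of Step 2 raises the entropy of layer $j$ by at least $\rho w\delta'^2/4$ in expectation, given the past. The total entropy of a layer is $O(gL)$. By concavity, Step 1 lowers it by $O(\alpha\rho L)$ per founder. Summing over the layers, the expected sum of $b_e$ for this kind of epoch is
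$$O\!\left(J\cdot\frac{gL+\alpha\rho L^2T}{\rho\eta^2}\right)=O(L^5g/\rho+T/L^{12}).\qquad∎$$

**Lemma 8.** *The expected spread of the cover is $O(\rho L^{36}W)$, plus a negligible term.*

*Proof.* Fix a layer. Step 1 lowers the deviation of each founder $x$ by $\alpha\rho\operatorname{dev}(x)$. By (A2), the averagings of epoch $e$ raise the total deviation by at most $2\rho b_e\operatorname{width}(e)$ in expectation. The total starts at zero and is never negative. Hence
$$\mathbb E\sum_e\ \sum_{x\text{ a founder of }e}\operatorname{dev}(x)\le\frac2\alpha\sum_eb_e\operatorname{width}(e),$$
where each deviation is taken at the start of $e$.

Let $\bar r_e$ be the mean of the references of $e$ over all layers. Let $\pi_e$ be the number of one of its founders, and let $\operatorname{dev}(e)=\mathbb E_{\bar r_e}|\pi-\pi_e|$. Averaging the last inequality over the layers and using (3) gives
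$$\mathbb E\sum_eb_e\operatorname{dev}(e)=O(LW/\alpha).$$

Any two epochs that contribute to one cluster are within $2h$ edges of each other. Their distance is therefore at most $2h\cdot29\eta\le1$. Let $a$ be the contributing epoch of least deviation. By (A3), a vertex $x$ adopted by a contributing epoch $e$ satisfies
$$|\pi(x)-\pi_a|\le\operatorname{width}(e)+4\operatorname{dev}(e).$$

The quota of $e$ has expectation $\lambda b_e$ and is independent of the distributions. Given everything but the priorities, $e$ contributes to $O(L^2)$ clusters in expectation. So the expected spread is $O(L^2\lambda LW/\alpha)=O(\rho L^{36}W)$. ∎

## 7 Maintenance of Strong Components

The algorithm consists of $O(L)$ *phases*. Each phase contains $O(L)$ *passes*, and each pass contains $O(L)$ *stages*. All of them run throughout the insertion sequence. After an insertion we update them in order, and nothing is ever sent back to an earlier one. Their purpose is to *flag* the arcs that lie on cycles.

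### 7.1 A Pass

The input to a pass is a cover $\mathcal K$ in which each cluster at most doubles in size after it is created. Let $\Sigma=\operatorname{size}(\mathcal K)$. Each pair consisting of a cluster and one of its vertices is a copy of that vertex. We group the copies of each vertex, $1/\varepsilon$ at a time, as they appear. Thus
$$g\le\min\{\Sigma,\ n+\varepsilon\Sigma\}.$$

There are $S$ stages, where $S$ is a sufficiently large constant multiple of $L$. Each stage has one stream and one splitter for each cluster. It also has a single merger, which receives the classes of all its splitters. The *output* of the pass is the union of the covers built by these mergers.

In stage 1, the stream of a cluster puts each of its vertices, on arrival, into one common cell. Each stage generates the streams of the next. Say that a veteran has failed if it fails in the splitter or is reported by the merger. Whenever a round ends, clear the corresponding stream of the next stage. Every round starts in the first of two modes.

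**Normal Mode:** Forward every put that the round absorbs. When a veteran fails, put it into the next stream, in its current cell. If more than $k/4$ veterans have failed, clear the next stream and use the second mode for the rest of the round.

**Labeling Mode:** Form a graph with one node for each pair (vertex, cell) that has occurred in the round, and with the arcs that join nodes of the same cell. Call this the *cell graph*. Give its nodes random priorities, and label each node with its best ancestor and its best descendant. Put every present vertex into the next stream, using the label of its current node as its cell. Put it again whenever this label changes.

The splitter and the merger run in the same way in both modes. Thus the merger's reports affect only later stages.

If a stream of cluster $K$ receives more than $L^9/\rho$ puts per initial vertex of $K$, we shut down that stage and all later stages for $K$, and we *export* $K$. The earlier stages continue to run.

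At the end of each insertion, for each cluster not exported, we flag the arcs whose ends share a cell in the stream generated by stage $S$.

**Lemma 9.** *After each insertion, a cycle that lies in a cluster of $\mathcal K$ lies in an exported cluster, or lies in a cluster of the output, or has all its arcs flagged. The probability that the pass ever flags an arc not then on a cycle is negligible.*

*Proof.* Suppose that the cluster has not been exported. The cycle lies in one cell at stage 1. Assume that it lies in one cell at stage $s$.

In labeling mode its vertices have equal labels, so it lies in one cell at the next stage. The same holds in normal mode if each of its vertices has failed or been put during the round. In the remaining case, Lemma 5 places the cycle in a class, and that class has an unreported member. By Lemma 6 the class lies in a cluster of the output. Induction on $s$ proves the first statement.

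For the second statement, fix a time, a cluster, and an arc $(u,v)$ that is not on a cycle. Suppose that $u$ and $v$ share a cell at stage $s$. In the cell graph of that stage, which we define in both modes, let $A$ be the set of ancestors of $v$ and $B$ the set of descendants of $u$. Let $\Phi_s=|A|+|B|$. If $u$ and $v$ do not share a cell, let $\Phi_s=0$. Because of the clears, each cell of the next cell graph is a subgraph of a cell of this one. So $\Phi_{s+1}\le\Phi_s$.

Suppose that stage $s$ is in labeling mode. This event and the cell graph are independent of the priorities, so the best node $z$ of $A\cup B$ is uniformly distributed. If $z\in A\cap B$, then $u$ and $v$ get different labels, since equal labels would give $v\leadsto z\leadsto u$.

Suppose next that $z\in A\setminus B$ and that the labels are equal. The common label is $(z,z')$ for some $z'$ worse than $z$. A node $w$ can have had this label only at a time when $z$ reached $w$ and $w$ did not reach $z$. Reachability only grows, so this cannot hold both for $(z,w)$ and for $(w,z)$. It follows that the number of nodes that $A$ loses, summed over all choices of $z\in A$, is at least $|A|^2/2$.

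The same argument applies to $B$. The expected decrease of $\Phi$ is therefore at least
$$\frac{|A|^2+|B|^2}{2|A\cup B|}\ge\frac{\Phi_s}{4}.$$

A stage in normal mode passes on at most half of its present vertices. So if $u$ and $v$ share a cell after stage $S$, then at least $S-L$ stages are in labeling mode. The product of $\Phi_s$ and $(4/3)^{t}$, where $t$ counts the labeling stages before $s$, is a supermartingale. Hence the arc is flagged with probability at most $2n(3/4)^{S-L}$. A union bound completes the proof. ∎

**Lemma 10.** *In expectation, a pass takes $\tilde O(\Sigma)$ time and exports clusters of total size at most $\Sigma/2$. Its output has expected size $O(L^{22}(n+\varepsilon\Sigma))$ and, up to a negligible term, expected spread*
$$O(\varepsilon L^{65})\sum_{K\in\mathcal K}|K|\operatorname{width}(K).$$

*Proof.* Let $X_s$ be the expected number of puts received by stage $s$, over all clusters, and let $F_s$ be the expected number of failures there. By Lemmas 5 and 7,
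$$F_s=O(X_s/L^3+L^5g/\rho).$$
The label of a node changes $O(L)$ times in expectation. So a round that enters labeling mode generates $O(Lk)$ puts, and such a round has more than $k/4$ failures. Hence
$$X_{s+1}\le X_s+O(L)F_s\le(1+O(L^{-2}))X_s+O(L^6g/\rho).$$
Since $X_1=\Sigma$ and $S=O(L)$,
$$\sum_sX_s=O(L\Sigma+L^8g/\rho)=O(L^8\Sigma/\rho).$$

This gives the time bound. An exported cluster $K$ accounts for at least $L^9|K|/(2\rho)$ puts, so the expected exported size is $O(\Sigma/L)$. By Lemmas 5 and 7, the expected size of the output is
$$\sum_sO(L^2g+\rho L^{14}X_s)=O(L^{22}g+\rho L^{15}\Sigma),$$
which is within the stated bound.

A splitter for $K$ processes at most $L^9|K|/\rho$ puts. By Lemmas 5 and 8, one stage therefore contributes expected spread
$$O(\rho L^{55})\sum_K\Big(\frac Yf+\frac{\varepsilon L^9}{\rho}\Big)|K|\operatorname{width}(K)=O(\varepsilon L^{64})\sum_K|K|\operatorname{width}(K).$$
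Summing over the stages completes the proof. ∎

### 7.2 A Phase

Lemma 10 bounds the spread of the output in terms of the widths of the input. To apply it repeatedly, we must first convert small spread into small width. A phase does the following to its input cover $\mathcal K$.

**Step 1 (trim):** For each cluster $K$, run the search of Section 3.1 on the subgraph induced by $K$. Every vertex is a terminal and is switched on. Take $Q=\Theta(L)$, large enough that in expectation at most half the vertices ever lack a bracket. For each bracket, the vertices that have ever had it form a *trimmed* cluster. Repeat the process on the set of vertices that have ever lacked a bracket. Give up if this set is nonempty after $\Theta(L)$ repetitions.

**Step 2 (limit growth):** Whenever a trimmed cluster reaches twice its initial size, stop adding vertices to it, and continue with a new cluster that has the same vertices.

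**Step 3 (run passes):** Give the resulting cover to a pass. Give the clusters exported by each pass to a further pass. Give up if anything is exported after $\Theta(L)$ passes. The output $\mathcal K'$ of the phase is the union of the outputs of the passes.

**Lemma 11.** *A phase gives up with negligible probability. Until it does, every cycle in a cluster of $\mathcal K$ lies in a cluster of $\mathcal K'$ or has all its arcs flagged. The expected time is $\tilde O(\operatorname{size}(\mathcal K))$, and*
$$\mathbb E\operatorname{size}(\mathcal K')\le\tfrac12\operatorname{size}(\mathcal K)+O(L^{23}n),$$
$$\mathbb E\operatorname{spread}(\mathcal K')\le\tfrac12\operatorname{spread}(\mathcal K)+\text{a negligible term}.$$

*Proof.* Each repetition in Step 1, and each pass in Step 3, at least halves the expected size of what remains. So the probability of giving up is negligible. By Lemma 2, each cycle lies in a trimmed cluster. Lemma 9 then gives the statement about cycles.

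By Lemma 2(a), the trimmed clusters have expected total size $O(L^2)\operatorname{size}(\mathcal K)$. For any $a$, the cluster with bracket $(z,z')$ has width at most $|\pi(z)-a|+|\pi(z')-a|$. Choose $a$ optimally for the original cluster, and apply Lemma 2(b) to each of the $O(L)$ repetitions. This shows that the trimmed clusters $K'$ satisfy
$$\mathbb E\sum|K'|\operatorname{width}(K')=O(L^5)\operatorname{spread}(\mathcal K).$$
Step 2 changes both bounds by a constant factor.

The input to each pass is a subfamily of these clusters. Summing Lemma 10 over the passes gives expected size $O(L^{23}n+\varepsilon L^{24}\operatorname{size}(\mathcal K))$ and expected spread $O(\varepsilon L^{71})\operatorname{spread}(\mathcal K)$, plus a negligible term. The lemma follows because $\varepsilon=L^{-72}$. ∎

### 7.3 The Complete Algorithm

Let $\mathcal K_0$ consist of one cluster containing all the vertices. Let $\mathcal K_{i+1}$ be the output of a phase whose input is $\mathcal K_i$. Use $P$ phases, where $P$ is a sufficiently large constant multiple of $L$. Flag every arc whose ends share a cluster of $\mathcal K_P$.

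If the size of some $\mathcal K_i$ exceeds $n^2$, give up. For the analysis, imagine instead that this cover is truncated at that size before it is passed on. Then every subroutine has an input of polynomial size that is independent of its random bits.

Store the components in a disjoint-set structure, and keep a *pool* of flagged arcs. After each insertion, add the newly flagged arcs to the pool. Regard the pool as a graph on the current components, and find its strong components in linear time [20]. Unite the components accordingly, and remove from the pool every arc that now lies within a component.

*Proof of Theorem 1.* By Lemma 11, every arc on a cycle has been flagged, unless the algorithm has given up. So every new component is found. Components are united only along actual cycles. Hence the answers are always correct.

By Lemma 11, each $\mathcal K_i$ has expected size $O(L^{23}n)$, and the phases take $\tilde O(n)$ expected time. By Markov's inequality, the probability of giving up is $\tilde O(1/n)$. So giving up adds $\tilde O(n)$ to the expected time.

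Fix any prefix of the insertions. The spread of $\mathcal K_0$ is at most $n^2$, so by Lemma 11 the expected spread of $\mathcal K_P$ is negligible. Spread is an integer. Except with negligible probability, therefore, the spread is zero, and every cluster of $\mathcal K_P$ lies within a current strong component.

Take a union bound over the prefixes and apply Lemma 9. Except with negligible probability, every flagged arc is on a cycle when it is flagged. In that case the pool is emptied after every insertion and costs $\tilde O(n)$ time in all. Otherwise it costs $\tilde O(n^2)$ time, which adds negligibly to the expectation.

The expected total time is thus $\tilde O(n)$. Undoing the degree reduction of Section 2 gives the theorem. ∎

## 8 Simple Extensions

The algorithm need not know the number of arcs or vertices in advance. It can restart whenever their sum doubles, which increases the time by a constant factor.

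To return the first cycle explicitly, do one search from the head of the arc that creates it. This takes $O(m)$ time.

We assumed a fixed insertion sequence. The partition into strong components is determined by the graph, so it reveals nothing about the random bits. The time bound therefore also holds if each insertion is chosen after seeing the current partition.

A 2-CNF formula is unsatisfiable exactly when some variable and its negation lie in one strong component of its implication graph. We can test for this at each union by scanning the smaller component. So the satisfiability of a 2-CNF formula can be maintained under clause insertions in polylogarithmic expected amortized time.

## 9 Concluding Remarks

We have determined the randomized amortized complexity of incremental cycle detection and strong component maintenance, up to polylogarithmic factors, at every density. We made no attempt to reduce the exponent $c$. With our parameters it is on the order of a thousand, so the algorithm is not practical. A version with a small exponent would be valuable.

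Unlike the algorithms of [1, 3, 6, 12], but like that of [7], our algorithm does not maintain a topological order. Its clusters overlap, and we do not know how to combine what is learned in different clusters into a single order. Whether an order can be maintained in polylogarithmic amortized time is left open.

Randomness is also essential to our analysis, which depends on no subroutine ever seeing the effects of its own random choices in its input. We do not know whether a deterministic algorithm can achieve the same bound.
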